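\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\e}{\varepsilon}
\newcommand{\dt}{\partial_t}
\newcommand{\dz}{\partial_z}
\newcommand{\nh}{\nabla_h}
\newcommand{\nep}{\nabla_\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dvh}{\operatorname{div}_h}
\newcommand{\su}{\mathsf u}
\newcommand{\vt}{\vartheta}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cI}{\mathcal I}
\newcommand{\cT}{\mathcal T}
\newcommand{\cR}{\mathcal R}
\newcommand{\cK}{\mathcal K}
\newcommand{\n}[1]{\lVert #1\rVert}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks

\title{Global justification of the primitive equations with temperature\\
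from the Navier--Stokes--Fourier system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Navier--Stokes--Fourier system for a perfect gas in a rotating,
heated layer under constant gravity, when the aspect ratio, the Mach number and
the Froude number all equal a small parameter. The data may carry a slow wave, a
horizontal acoustic wave and a vertical acoustic wave, each of arbitrary size.
Under a generic condition on the initial temperature, we prove that a unique
strong solution exists for all time once the parameter is small. It converges to
the solution of the viscous primitive equations with temperature on every
bounded time interval, and at large times it stays close to their global
attractor. Horizontal variations of temperature refract the vertical acoustic
wave. This rules out the uniform higher-order estimates known for isothermal
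flow. It also destroys the wave instantly in the limit, which makes the global
result possible.
\end{abstract}

\tableofcontents

\section{Introduction}

The atmosphere and the ocean are thin layers of fluid. They move slowly compared
with sound, and differences of temperature drive their circulation. The standard
model for such flows, the primitive equations (PEs), combines the hydrostatic
and the Boussinesq approximations. We derive this model from the equations of a
compressible, viscous, heat-conducting fluid, for large data and for all time.

Let $\Omega=\mathbb T^2\times(0,1)$, with $\mathbb T=\mathbb R/\mathbb Z$, points
$(x_h,z)$ and boundary $\Gamma$. We start from the dimensionless
Navier--Stokes--Fourier system
\begin{subequations}\label{NSF}
\begin{gather}
\dt\rho+\dv(\rho u)=0,\qquad p=\rho\theta,\\
\rho(D_tv+f_0v^\perp)+\e^{-2}\nh p=\Delta v,\\
\rho D_tw+\e^{-4}\dz p=-\e^{-3}\rho+\Delta w,\\
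c_v\rho D_t\theta+p\dv u=\kappa\Delta\theta+\e^2\bigl(|\nabla v|^2+\e^2|\nabla w|^2\bigr)+\e Q,\\
w=0,\quad \dz v=0,\quad \dz\theta=0\qquad\text{on }\Gamma .
\end{gather}
\end{subequations}
The unknowns are the density $\rho$, the temperature $\theta$ and the velocity
$u=(v,w)$, and $D_t=\dt+u\cdot\nabla$. The constants $c_v,\kappa>0$ and
$f_0\in\mathbb R$ are fixed, and we put $c_p=c_v+1$, $\gamma=c_p/c_v$. The heat
source $Q(x_h,z)$ is real analytic on $\overline\Omega$ and has mean zero. It
may be arbitrarily large. The limit as $\e\to0$ will be the PEs with temperature,
\begin{subequations}\label{PE}
\begin{gather}
\dvh v_p+\dz w_p=0,\qquad \dz\Pi_p=\vt_p,\\
\dt v_p+u_p\cdot\nabla v_p+f_0v_p^\perp+\nh\Pi_p=\Delta v_p,\\
c_p(\dt\vt_p+u_p\cdot\nabla\vt_p)+w_p=\kappa\Delta\vt_p+Q,
\end{gather}
\end{subequations}
with $u_p=(v_p,w_p)$ and $w_p=\dz v_p=\dz\vt_p=0$ on $\Gamma$.

\smallskip

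The mathematical theory of the PEs goes back to Lions, Temam and Wang
\cite{LTW}. Cao and Titi \cite{CT} proved global regularity, and Ju \cite{Ju}
constructed the global attractor. The PEs without temperature were derived from
the incompressible Navier--Stokes equations in \cite{AG,LiT}. Pu and Zhou
\cite{PZ} derived the PEs with temperature from the Boussinesq equations on
bounded time intervals. These works assume incompressibility from the start.

At aspect ratio one, the low Mach number limit for ill-prepared data was studied
by averaging in \cite{Sch,LM,Mas}. Danchin \cite{Dan} showed that periodic
barotropic flows remain regular as long as the limit does. The Boussinesq
equations were obtained from weak solutions of the Navier--Stokes--Fourier
system in \cite{FN,BFO}. For strong solutions, uniform estimates on a short time
interval are known with heat conduction \cite{Ala,Sun}, with boundaries
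\cite{MRS}, and with strong stratification \cite{OW}.

In thin layers, Liu and Titi justified the hydrostatic limit at fixed Mach number
\cite{LT24} and the low Mach number limit of the compressible PEs \cite{LT23};
see also \cite{Mu}. The work closest to ours is that of Lin and Liu \cite{LL},
who took both limits at once, in the scaling of \eqref{NSF}. They identified a
slow wave, a horizontal acoustic wave of frequency $\e^{-1}$ and a vertical
acoustic wave of frequency $\e^{-2}$, and they allowed all three to be large.
Their theorem concerns isothermal flow on a short time interval, in a periodic
box, with a gravity potential whose derivatives are $O(\e)$. Its limit has no
buoyancy. For general systems with three time scales, see \cite{CJS,SX}.

\smallskip

Temperature changes the problem in an essential way. The sound speed now varies
by $O(\e)$, so the frequency of the vertical wave varies by $O(\e^{-1})$ from one
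column of fluid to the next. Horizontal derivatives of this wave are not
uniformly bounded, and the estimates of \cite{LL} have no counterpart for
\eqref{NSF}; see Section \ref{sec:remarks}. We therefore control the acoustic
waves in $L^2$ only, through the operator $\e(\dt+w\dz)$, and close the nonlinear
estimates with a quarter of a horizontal derivative on the slow variables. We then
show that the same refraction sends the vertical wave to small scales, where
diffusion removes it. What remains is a two-dimensional acoustic wave and a
solution of \eqref{PE}, and both are globally regular. To pass from long times to
all times, we show that the slow flow, however strong, gives no energy to the
acoustic waves on average.

Informally, the results are as follows. Precise statements are in Section
\ref{sec:main}.

\begin{theorem}[Uniform stability and asymptotic limit]
For initial slow, horizontal and vertical waves of any size, system \eqref{NSF}
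has a unique strong solution on a time interval independent of $\e$. It converges
there to the solution of \eqref{PE}.
\end{theorem}

\begin{theorem}[Global justification]
Suppose that the initial temperature is generic, or that the initial acoustic
waves are small. Then for small $\e$ the solution exists for all $t\ge0$, with
bounds uniform in $t$ and $\e$. The convergence holds on every bounded time
interval. The distance from the solution to the global attractor of \eqref{PE}
tends to zero as $\e\to0$ and $t\to\infty$, in any manner.
\end{theorem}

To our knowledge, this is the first derivation of the PEs with temperature from a
compressible fluid, even locally in time. Section \ref{sec:formal} gives the
formal limit. Section \ref{sec:reform} contains the reformulation, the main
theorems and the facts we need about \eqref{PE}. The proofs occupy Sections
\ref{sec:uniform}--\ref{sec:global}, and Section \ref{sec:remarks} discusses the
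scope of the results.

\section{Formal asymptotic limit}\label{sec:formal}

\subsection{Nondimensionalization}

Let $L$, $H$ and $V$ be the width, depth and horizontal speed of the flow. Let $G$
be the gravity and $c_0$ the reference isothermal sound speed. We measure time in
units of $L/V$ and vertical velocity in units of $VH/L$. As in \cite{LL}, we take
\[
H/L=V/c_0=V/\sqrt{GL}=\e,
\]
and use eddy coefficients whose vertical part is $\e^2$ times their horizontal
part. This gives \eqref{NSF}. Since $GH/c_0^2=\e$, the stratification is weak.
For $Q=0$, the state $\rho=e^{-\e z}$, $\theta=1$, $u=0$ is an equilibrium.

\subsection{The hydrostatic-Boussinesq approximation}

Substitute $\theta=1+\e\vt_p+\cdots$, $p=e^{-\e z}(1+\e^2\Pi_p+\cdots)$ and
$u=u_p+\cdots$. At leading order, the vertical momentum equation gives
$\dz\Pi_p=\vt_p$. The continuity equation gives
$\dv u=\e(w_p+D_t\vt_p)+\cdots$. Thus $u_p$ is solenoidal, and the work
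$p\dv u$ contributes $w_p+D_t\vt_p$ to the temperature equation. The result is
\eqref{PE}.

\section{Reformulation, linear wave analysis, and the limit system}\label{sec:reform}

\subsection{Reformulation and main theorems}\label{sec:main}

We write $\n{\cdot}$ for the norm of $L^2(\Omega)$ and $\int$ for the integral
over $\Omega$. Further, $\bar g=\int_0^1g\,dz$, $\tilde g=g-\bar g$,
$\Lambda=(1-\Delta_h)^{1/2}$ and $\nep=(\nh,\e^{-1}\dz)$. Define
\begin{gather*}
\rho=e^{\e(r-z)},\qquad \theta=e^{\e\vt},\qquad q=r+\vt,\qquad
\sigma=c_v\vt-r,\qquad b=\e^{-1}(1-\theta^{-1}),\\
W=\e w,\qquad \su=(v,W),\qquad \su^\perp=(v^\perp,0),\qquad
U=(r,\su,\vt),\qquad d=\dv u=\nep\cdot\su .
\end{gather*}
Then $p=e^{\e(q-z)}$, and \eqref{NSF} becomes
\begin{subequations}\label{sys}
\begin{gather}
D_tr+\e^{-1}d=w,\label{sys-r}\\
\theta^{-1}(D_t\su+f_0\su^\perp)+\e^{-1}\nep q=\e^{-1}be_3+p^{-1}\Delta\su,\label{sys-u}\\
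c_vD_t\vt+\e^{-1}d=\kappa\rho^{-1}\Delta\vt+h,\label{sys-t}
\end{gather}
\end{subequations}
where $h=\e\kappa\rho^{-1}|\nabla\vt|^2+\e p^{-1}|\nabla\su|^2+p^{-1}Q$. In
particular,
\begin{equation}\label{entropy}
D_t\sigma+w=\kappa\rho^{-1}\Delta\vt+h,\qquad \sigma=c_p\vt-q .
\end{equation}

A \emph{strong solution} satisfies $U\in C_tH^2$,
$(\su,\vt)\in L^2_tH^3\cap H^1_tH^1$ and the boundary conditions. We use the
standard local theory for fixed $\e$. Data in $H^2$ that satisfy the boundary
conditions generate a unique strong solution, which continues as long as
$\n{U}_{H^2}$ stays bounded. This follows by the usual iteration between a
transport equation and scalar heat equations, as in \cite{VZ}. The anisotropic
factors in \eqref{sys} multiply only terms of order at most one and do not affect
the iteration.

The acoustic waves will be measured by
\[
\cT=\dt+w\dz,\qquad X_g=\e\cT g,\qquad X=(X_r,X_\su,X_\vt),\qquad \Xi=(X_\su,X_\vt).
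\]
Our energy and dissipation functionals are
\begin{align*}
\cE_1&=\n{U}_{H^1}^2+\n{\dz w,\e^{-1}\dz q}^2+\e^2\n{U}_{H^2}^2,
&\cE_2&=\n{\Lambda^{1/4}\dz(v,\vt)}^2,\\
\cD_1&=\n{U}_{H^2}^2+\n{\dz w,\e^{-1}\dz q,X}_{H^1}^2+\e^2\n{\su,\vt}_{H^3}^2,
&\cD_2&=\n{\Lambda^{1/4}\dz(v,\vt)}_{H^1}^2,
\end{align*}
together with
\[
\cE=\cE_1+\cE_2,\qquad \cD=1+\cD_1+\cD_2,\qquad \cI=\cE+\e^{-1}\n{\dz q}_{H^1}^2 .
\]

\begin{theorem}[Uniform stability]\label{thm:local}
For every $M_0$ there are $T_0,\e_0,M>0$ with the following property. If
$\e\le\e_0$ and the data belong to $H^2$, satisfy the boundary conditions and obey
$\cI(0)\le M_0$, then the strong solution exists on $[0,T_0]$ and
\[
\sup_{[0,T_0]}\cE+\int_0^{T_0}\cD\,dt\le M .
\]
\end{theorem}

To state the limit, set $m=\int q$ and $q'=q-m$. Let $\varphi(x_h)$ be the
mean-zero solution of $\Delta_h\varphi=\dvh\bar v=\bar d$. The \emph{slow
variables} are
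\[
v_s=\mathbb Pv:=v-\nh\varphi,\qquad \vt_s=\vt-q'/c_p .
\]
Consider data, indexed by $\e$, that satisfy the boundary conditions and
\begin{equation}\tag{H}\label{H}
\sup_\e\Bigl(\n{r_0,v_0,w_0,\vt_0}_{H^2}+\n{\e^{-1}\dz q_0}_{H^1}\Bigr)<\infty,\qquad
(v_s,\vt_s)(0)\to(v_{p,0},\vt_{p,0})\ \text{ in }L^2 .
\end{equation}
Then $\cI(0)$ is bounded. The bound in \eqref{H} has the same scaling as that of
\cite{LL} and involves fewer derivatives. Let $(v_p,w_p,\vt_p)$ be the global
solution of \eqref{PE} with data $(v_{p,0},\vt_{p,0})$; see Proposition
\ref{prop:PE}. For a function $g$ on $\Omega$ put
$g_{[n]}(x_h)=2\int_0^1g\sin^2(n\pi z)\,dz$. The generic condition is
\begin{equation}\tag{G}\label{G}
(\vt_{p,0})_{[n]}\ \text{ is not constant on }\mathbb T^2,\quad\text{for every }n\ge1 .
\end{equation}

\begin{theorem}[Asymptotic limit with general data]\label{thm:limit}
Assume \eqref{H}, and let $T=T_0$. As $\e\to0$, $\rho$ and $\theta$ tend to $1$
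uniformly, and
\begin{equation}\label{conv}
\begin{aligned}
(v_s,\vt_s)&\to(v_p,\vt_p)&&\text{in }C([0,T];H^s)\cap L^2(0,T;H^{1+s})\ \text{ for all }s<1,\\
(v,w,\vt)&\rightharpoonup(v_p,w_p,\vt_p)&&\text{weakly in }L^2(0,T;H^1).
\end{aligned}
\end{equation}
If \eqref{G} holds, then the vertical acoustic wave vanishes strongly:
\begin{equation}\label{conv-w}
w\to w_p,\qquad \dz w\to\dz w_p,\qquad \e^{-1}\dz q-\vt\to0
\qquad\text{in }L^2((0,T)\times\Omega).
\end{equation}
\end{theorem}

Let $\mathcal A$ be the set of values of all solutions $(v_p,\vt_p)$ of \eqref{PE}
that are defined for $t\in\mathbb R$, are bounded in $H^1$, and have the same
$\int\vt_p$ and $|\int v_p|$ as the limit data. This is the global attractor of
\eqref{PE} at these values of the two conserved quantities.

\begin{theorem}[Global justification]\label{thm:global}
There is $\delta_0=\delta_0(c_v,\kappa)>0$ such that the following holds. Assume
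\eqref{H}, and assume either \eqref{G} or
\begin{equation}\tag{S}\label{S}
\n{\dv u_0,\ \nep q_0-\vt_0e_3}\le\delta_0\qquad\text{for all }\e .
\end{equation}
Then there are $\e_0,M>0$ such that, for $\e\le\e_0$, the strong solution of
\eqref{NSF} exists for all $t\ge0$ and
\begin{equation}\label{global-bound}
\sup_{t\ge0}\Bigl(\cE(t)+\int_t^{t+1}\cD\,ds\Bigr)\le M .
\end{equation}
The conclusions of Theorem \ref{thm:limit} hold for every $T<\infty$. Moreover,
\begin{equation}\label{attr}
\lim_{(\e,t)\to(0,\infty)}\operatorname{dist}_{L^2}\bigl((v,\vt)(t),\mathcal A\bigr)=0 .
\end{equation}
\end{theorem}

\begin{remark}
Condition \eqref{G} restricts the size of none of the three waves. It holds
whenever one column of fluid is initially warmer than another at every height.
It also holds on an open dense set of data in $L^2$. Indeed, adding
$s\cos2\pi x_1$ to $\vt_{p,0}$ gives \eqref{G} and a nonconstant $\bar\vt_{p,0}$
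for all but countably many $s$. These two properties together are stable under
small perturbations, because $g_{[n]}\to\bar g$ and $\n{g_{[n]}}\le2\n g$.
\end{remark}

\subsection{Linear wave analysis}\label{sec:waves}

This subsection is heuristic and is not used in the proofs. The most singular
terms of \eqref{sys} form the system
\[
\dt\sigma=0,\qquad \gamma^{-1}\dt q+\e^{-1}\nep\cdot\su=0,\qquad
\dt\su+\e^{-1}\nep q=0 .
\]
It has the three kinds of waves described in \cite{LL}. The slow wave is
$(v_s,\vt_s)$. The horizontal wave $(\bar q',\nh\varphi)$ has frequency
$\sqrt\gamma|l|/\e$ at wave vector $l$. The $n$-th vertical wave has frequency
close to $\omega_n/\e^2$, where $\omega_n=\sqrt\gamma\,n\pi$. The true sound speed
is $\sqrt{\gamma\theta}$, which changes the last frequency to
\[
\frac{\omega_n}{\e^2}+\frac{\omega_n}{2\e}\,\vt_{[n]}(x_h,t)+O(1).
\]
Where $\nh\vt_{[n]}\neq0$, the wave acquires a horizontal wave number of order
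$t/\e$. One expects diffusion to damp it by a factor $\exp(-ct^3/\e^2)$.
Proposition \ref{prop:refraction} is a rigorous qualitative version of this.

\subsection{The limit system}

Let $\mathbb E_T$ consist of the pairs
$Y=(v,\vt)\in L^2(0,T;H^2)\cap H^1(0,T;L^2)$ with $\dvh\bar v=0$ and $\dz Y=0$ on
$\Gamma$. It embeds in $C([0,T];H^1)\cap L^4(0,T;H^{3/2})$. The next result is
essentially known. Our boundary conditions differ from those in the literature, so
we include a proof. The a priori bound follows \cite{CT,HK}. The analyticity
comes from Angenent's parameter trick \cite{Ang}, which was applied to the PEs in
\cite{GGHHK}.

\begin{proposition}\label{prop:PE}
For $Y_0=(v_{p,0},\vt_{p,0})\in H^1$ with $\dvh\bar v_{p,0}=0$, system \eqref{PE}
has a unique solution $Y=(v_p,\vt_p)$ that lies in $\mathbb E_T$ for every $T$. It
conserves $\int\vt_p$ and $|\int v_p|$, and
\begin{equation}\label{PE-energy}
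\tfrac12\tfrac{d}{dt}\bigl(\n{v_p}^2+c_p\n{\vt_p}^2\bigr)
+\n{\nabla v_p}^2+\kappa\n{\nabla\vt_p}^2=\int Q\vt_p .
\end{equation}
\begin{enumerate}
\item[(i)] For $t\ge t_0>0$ we have $\n{Y(t)}_{H^2}\le C(t_0,\n{Y_0}_{H^1})$.
There is $R$, depending on $Y_0$ only through the conserved quantities, such that
$\n{Y(t)}_{H^2}\le R$ for $t\ge t_1(\n{Y_0}_{H^1})$.
\item[(ii)] Under \eqref{G}, for every $n$ and almost every $t$, all level sets of
$(\vt_p(t))_{[n]}$ have measure zero.
\end{enumerate}
\end{proposition}

\begin{proof}
We drop the index $p$. After applying $\mathbb P$, the system reads
$\dt Y+AY+LY+B(Y,Y)=(0,Q/c_p)$. Here $A$ is a diagonal Neumann Laplacian and
$L:H^1\to L^2$ is bounded. Estimating $w$ in $L^\infty_zL^4_h$ and $\dz Y'$ in
$L^2_zL^4_h$ gives
\begin{equation}\label{bilinear}
\n{B(Y,Y')}\le C\n{Y}_{H^{3/2}}\n{Y'}_{H^{3/2}} .
\end{equation}
Local existence and uniqueness follow by contraction in $L^4H^{3/2}$. The
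conservation laws and \eqref{PE-energy} follow by integration.

\emph{A priori bound.} On a bounded interval, \eqref{PE-energy} bounds $\n Y$ and
the integral of $K=1+\n Y_{H^1}^2$. The force $F=-f_0v^\perp-\nh\int_0^z\vt$
satisfies $\n F^2\le CK$, and
\[
\dt\tilde v+u\cdot\nabla\tilde v-\Delta\tilde v
=-\tilde v\cdot\nh\bar v+\dvh\overline{\tilde v\otimes\tilde v}+\tilde F .
\]
Test with $|\tilde v|^2\tilde v$, and put $N=\n{\tilde v}_{L^4}^2$,
$D=\n{\,|\tilde v||\nabla\tilde v|\,}$ and $P=N(N+D)$. By the Ladyzhenskaya and
Sobolev inequalities, the three terms on the right contribute at most
$C(K^{1/2}P+K^{1/4}DP^{1/2}+K^{1/2}P^{3/4})$. Hence
$\frac d{dt}N^2+D^2\le CK(1+N^2)$. The two-dimensional equation for $\bar v$ gives
$\frac d{dt}\n{\nh\bar v}^2\le C(D^2+K)$. Thus $v$ is bounded in $L^4$. For
$\zeta=\dz v$ we then have
\[
\tfrac d{dt}\n\zeta^2+\n{\nabla\zeta}^2\le C\n v_{L^4}^8\n\zeta^2+CK,\qquad
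\n{w\dz v}^2\le C\n v_{H^1}\n v_{H^2}\n\zeta\n\zeta_{H^1}.
\]
Testing with $-\Delta v$ now bounds $v$ in $L^\infty H^1\cap L^2H^2$. The same
bound for $\vt$ follows from \eqref{bilinear}. So $Y$ is global and
$\n Y_{\mathbb E_T}\le C(T,\n{Y_0}_{H^1})$.

\emph{Analyticity.} By \eqref{bilinear}, a solution $Z$ of the linearized equation
with source $F'$ obeys
\[
\tfrac d{dt}\n Z_{H^1}^2+c\n Z_{H^2}^2\le C(1+\n Y_{H^{3/2}}^4)\n Z_{H^1}^2+C\n{F'}^2 .
\]
Hence the linearization is an isomorphism from $\mathbb E_T$ onto the space of
sources and data. The function $Y((1+\lambda)t,x_h+t\xi,z)$ solves an equation that
depends analytically on $(\lambda,\xi)$. By the implicit function theorem it is an
analytic $\mathbb E_T$-valued function of $(\lambda,\xi)$ near $0$. Therefore
$(t,\xi)\mapsto Y(t,\cdot+\xi,\cdot)\in H^1$ is analytic for $t>0$.

Under \eqref{G}, some nonconstant Fourier mode of $\vt_{[n]}$ is present at $t=0$.
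Its coefficient is continuous on $[0,\infty)$ and analytic on $(0,\infty)$, so it
has at most countably many zeros. At all other positive times $\vt_{[n]}$ is a
nonconstant analytic function on $\mathbb T^2$. This proves (ii).

The derivative at $\lambda=0$ is $t\dt Y$. It solves the linearized equation with
source $\dt Y$ and zero data. Hence $tY\in H^1(0,2;H^2)$, and
$\n{Y(t)}_{H^2}\le C(\n{Y_0}_{H^1})/t$ for $t\le2$. By \eqref{PE-energy} and
Poincar\'e's inequality,
$\int_{t-2}^{t-1}\n Y_{H^1}^2\le Ce^{-ct}\n{Y_0}^2+R_0^2$, where $R_0$ depends on
$Y_0$ only through the conserved quantities. Restarting from a suitable time in
$[t-2,t-1]$ proves (i).
\end{proof}

\section{Uniform-in-$\e$ estimate}\label{sec:uniform}

In this section the solution obeys the a priori assumption
\begin{equation}\label{apriori}
\sup_{[0,T]}\cE+\int_0^T\cD\,dt\le M,
\end{equation}
and $\e$ is small in terms of $M$. We write $A\lesssim B$ for $A\le C_MB$. The
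constants $C,c$ do not depend on $M$, $T$ or $\e$. The energy identities below
hold for strong solutions by the usual regularization.

\subsection{Product estimates}

By interpolation and Agmon's inequality,
\begin{equation}\label{small}
\n{\e U}_{L^\infty}+\n{\e\nabla U}_{L^3}\lesssim\e^{1/2}.
\end{equation}
So multiplication by $\rho^{\pm1}-1$, $\theta^{\pm1}-1$ or $p^{\pm1}-1$ has norm
$\lesssim\e^{1/2}$ on $L^2$ and on $H^1$. Multiplying \eqref{sys} by $\e$, we
obtain
\begin{equation}\label{stokes}
\begin{aligned}
d&=-X_r+R_1,\\
\nep q-\e\Delta\su&=F_\su:=-X_\su+\vt e_3+R_2,\\
d-\e\kappa\Delta\vt&=F_\vt:=-c_vX_\vt+R_3,
\end{aligned}
\qquad \n{R_j}\lesssim\e^{1/2},\quad \n{R_j}_{H^1}\lesssim\e^{1/2}\cD^{1/2}.
\end{equation}
Indeed, the $R_j$ consist of $\e w$, $\e v\cdot\nh U$, $\e f_0\su^\perp$, $\e h$,
$b-\vt$, and the above multipliers acting on $X_\su$, $\e\Delta\su$ and
$\e\Delta\vt$. No term $w\dz U$ appears, since it is part of $X$. In particular,
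$\n X^2\le C\cE_1+C_M\e$.

Call $g$ \emph{regular} if $\n g\lesssim1$ and $\n g_{H^1}\lesssim\cD^{1/2}$. Since
$w=0$ on $\Gamma$, the following are regular:
\[
U,\quad\nabla U,\quad w,\quad\dz w,\quad\e^{-1}\dz q,\quad X,\quad
\e\nabla^2\su,\quad\e\nabla^2\vt .
\]
Call a quantity \emph{negligible} if its size is $\lesssim\e^{1/6}\cD$. The letter
$\cR$ denotes any quantity with $|\cR|\lesssim\cD^{7/8}+\e^{1/6}\cD$. Thus
$\int_0^t|\cR|\lesssim t^{1/8}+\e^{1/6}$.

\begin{lemma}\label{lem:prod}
Let $g_1,g_2,g_3$ be regular, and let $g$ be a component of $(\su,\vt)$.
\begin{enumerate}
\item[(a)] $\int|g_1g_2g_3|\lesssim\n{g_1}\cD^{3/4}$. This is negligible if $g_1$
is $\nabla W$, $\e\nabla^2\su$ or $\e\nabla^2\vt$.
\item[(b)] $\n{\Lambda^{1/4}\dz U}\lesssim1$, $\ \n{w\dz U}\lesssim\cD^{3/8}$, and
$\int|\nabla w||\dz U||g_1|\lesssim\cD^{7/8}$.
\item[(c)] $\n{\dz g\,\nabla W}+\n{W\nabla\dz g}\lesssim\e^{1/6}\cD^{1/2}$.
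Consequently $\n{\e\dt g-X_g}_{H^1}\lesssim\e^{1/6}\cD^{1/2}$.
\item[(d)] $\n{\,|\nabla W||\nabla\dz U|\,}\lesssim\e^{1/6}\cD$ and
$\n{\dz r\,\nabla^2W}\lesssim\cD^{7/8}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Use $\n{g_j}_{L^4}\lesssim\cD^{3/8}$. For the listed $g_1$ we have
$\n{g_1}\lesssim\min(1,\e\cD^{1/2})\le\e^{1/2}\cD^{1/4}$.

(b) For $v$ and $\vt$ the first bound is $\cE_2\le M$. The functions $\dz q$ and
$\dz W$ are $\lesssim\e$ in $L^2$ and $\lesssim\e^{-1}$ in $H^1$, and we
interpolate. Now $H^s(\mathbb T^2)\subset L^{2/(1-s)}$, so $\dz U$ is bounded in
$L^2_zL^{8/3}_h$. Combine this with
\[
\n w_{L^\infty_zL^8_h}\le C\n{\Lambda^{3/4}\dz w}\lesssim\cD^{3/8},\qquad
\n{\nh w}_{L^\infty_zL^2_h}\lesssim\cD^{1/2},\qquad
\n{g_1}_{L^2_zL^8_h}\lesssim\cD^{3/8}.
\]
The term containing $\dz w$ is covered by (a).

(c), (d) Differentiation in $z$ shows that
$\n f_{L^\infty_zH^s_h}^2\le C\n{\Lambda^{2s}f}\,\n{f,\dz f}$. We have
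$\n{\nabla W,\dz\nabla W}\lesssim\e\cD^{1/2}$, $\n W_{H^2}\lesssim\cD^{1/2}$ and
$\n W_{H^3}\lesssim\e^{-1}\cD^{1/2}$. Therefore, for $\frac12\le s\le1$,
\[
\n W_{L^\infty_zH^{1/2}_h}\lesssim\e^{1/2},\qquad
\n{\nabla W}_{L^\infty_zH^s_h}\lesssim\e^{1-s}\cD^{1/2},\qquad
\n{\nabla^2W}_{L^\infty_zL^2_h}\lesssim\cD^{1/2}.
\]
Next, $\n{\Lambda^{1/2}\nabla\dz g}\lesssim\e^{-1/3}\cD^{1/2}$. For $v$ and $\vt$
this is interpolation between $\cD_2$ and $H^3$. For $W$ it follows from the bounds
just listed. H\"older's inequality, with $s=\frac34$ and $s=\frac12$, gives (c)
and the first part of (d) for $\su$ and $\vt$. Agmon's inequality on $\mathbb T^2$
gives $\n{\dz\vt}_{L^2_zL^\infty_h}\le C\cE_2^{1/8}\cD_2^{3/8}$, so that
$\n{\dz\vt\,\nabla^2W}\lesssim\cD^{7/8}$. Finally $r=q-\vt$, and
\[
\n{\nabla W}_{L^\infty}\n{\nabla\dz q}\lesssim\e^{1/2}\cD,\qquad
\n{\nabla^2W}_{L^6}\n{\dz q}_{L^3}\lesssim\cD^{3/4}.\qedhere
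\]
\end{proof}

\subsection{Energy and acoustic wave estimates}

\begin{proposition}[Energy estimate]\label{prop:H1}
We have
\[
\tfrac12\tfrac d{dt}\bigl(\n{r,\su}_{H^1}^2+c_v\n\vt_{H^1}^2\bigr)
+\n{\nabla\su,\Delta\su}^2+\kappa\n{\nabla\vt,\Delta\vt}^2=\cR .
\]
\end{proposition}

\begin{proof}
Write \eqref{sys-u} and \eqref{sys-t} as
\[
\dt\su+\e^{-1}\nep q-\Delta\su=\e^{-1}be_3+N_\su,\qquad
c_v\dt\vt+\e^{-1}d-\kappa\Delta\vt=N_\vt,
\]
where
\begin{align*}
N_\su&=-w\dz\su+bX_\su-\theta^{-1}(v\cdot\nh\su+f_0\su^\perp)+(p^{-1}-1)\Delta\su,\\
N_\vt&=-c_vu\cdot\nabla\vt+\kappa(\rho^{-1}-1)\Delta\vt+h .
\end{align*}
By \eqref{small} and Lemma \ref{lem:prod}(b),
$\n{N_\su,N_\vt}\lesssim\cD^{3/8}+\e^{1/2}\cD^{1/2}$. Test these equations with
$(1-\Delta)\su$ and $(1-\Delta)\vt$, and take the $H^1$ inner product of
\eqref{sys-r} with $r$. The field $\Delta u-\nabla d$ is solenoidal, and its normal
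component $\Delta_hw-\dz\dvh v$ vanishes on $\Gamma$. Hence
$\int\nep q\cdot\Delta\su=\int\nabla q\cdot\nabla d$, and the terms containing
$\e^{-1}d$ and $\e^{-1}\nep q$ cancel. Gravity contributes
\[
\int\bigl(bw+\nh b\cdot\nh w-b\,\dz^2w\bigr)\lesssim\cD^{1/2}.
\]
The remaining terms from \eqref{sys-r} are bounded by
$\n w_{H^1}\n r_{H^1}$ and by
$C\int\bigl((|d|+|\nabla v|)|r,\nabla r|^2+|\nabla w||\dz r||\nabla r|\bigr)$. Lemma
\ref{lem:prod}(a),(b) shows that they are $\cR$.
\end{proof}

As in \cite{LT24,LL}, we recover $w$ from an acoustic estimate. As in \cite{LL}, a
weight absorbs the gravity terms. Differentiating with $\cT$ instead of $\dt$ avoids
the terms $\e\dt w\,\dz U$, which have size $\e^{-1}$. Define
\[
\cE_X=\int p\bigl(X_r^2+\theta^{-1}|X_\su|^2+c_vX_\vt^2\bigr).
\]

\begin{proposition}[Acoustic wave estimate]\label{prop:X}
Up to a negligible error,
\begin{equation}\label{X-identity}
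\tfrac12\tfrac d{dt}\cE_X+\n{\nabla X_\su}^2+\kappa\n{\nabla X_\vt}^2=\mathcal N,
\end{equation}
where $|\mathcal N|\lesssim\cD^{7/8}$ and
\begin{align*}
\mathcal N=\int\Bigl[&(\nabla w\cdot\dz u)X_q+\dz w\,\frac{\dz q}{\e}X_W
-(X_v\cdot\nh v)\cdot X_v-X_v\cdot(X_r\nh r+c_vX_\vt\nh\vt)\\
&+X_qX_\su\cdot\nep q-\vt X_WX_\vt
+X_\vt\bigl(|X_\su|^2+\tfrac12X_r^2+\tfrac{c_v}2X_\vt^2\bigr)\Bigr].
\end{align*}
Moreover,
\begin{equation}\label{X-weak}
\begin{aligned}
\n{\dt X_W+\e^{-2}\theta\dz X_q-\e^{-1}X_\vt}_{H^{-1}}&\lesssim\cD,\\
\n{\dt X_q+\gamma\e^{-1}\nep\cdot X_\su-\e^{-1}X_W}_{(H^1)^*}&\lesssim\cD .
\end{aligned}
\end{equation}
\end{proposition}

\begin{proof}
Put $J=\nabla w\cdot\dz u$ and $B=(X_v,-v\cdot\nh W)$. Then
$\e\cT D_tg=D_tX_g+B\cdot\nabla g$ and $\cT d=\e^{-1}\nep\cdot X_\su-J$. Applying
$\e\cT$ to \eqref{sys} gives
\begin{align*}
D_tX_r+\e^{-1}\nep\cdot X_\su-\e^{-1}X_W&=J-B\cdot\nabla r,\\
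\theta^{-1}(D_tX_\su+f_0X_\su^\perp)+\e^{-1}\nep X_q-\e^{-1}\theta^{-1}X_\vt e_3
&=\e\cT(p^{-1}\Delta\su)+\dz q\,\nep w-\theta^{-1}B\cdot\nabla\su\\
&\qquad+\theta^{-1}X_\vt\,\e(D_t\su+f_0\su^\perp),\\
c_vD_tX_\vt+\e^{-1}\nep\cdot X_\su
&=\kappa\e\cT(\rho^{-1}\Delta\vt)+\e\cT h+J-c_vB\cdot\nabla\vt .
\end{align*}
We test with $pX$. Note that $X_W=0$ on $\Gamma$.

\emph{Transport and singular terms.} Since $p=\rho\theta$, the transport terms give
$\frac12\frac d{dt}\cE_X-\frac12\int p\,\e D_t\vt\,(X_r^2+c_vX_\vt^2)$. Since
$\nep p=p(\e\nep q-e_3)$, the singular terms add up to
\[
\frac1\e\int p\Bigl[\nep\cdot(X_qX_\su)-X_W(X_r+\theta^{-1}X_\vt)\Bigr]
=\int p\bigl(bX_WX_\vt-X_qX_\su\cdot\nep q\bigr).
\]

\emph{Diffusion.} We have
\begin{align*}
p\,\e\cT(p^{-1}\Delta\su)&=\e\cT\Delta\su-(X_q-W)\e\Delta\su,\\
p\,\e\cT(\rho^{-1}\Delta\vt)&=\theta\bigl[\e\cT\Delta\vt-(X_r-W)\e\Delta\vt\bigr].
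\end{align*}
The last term in each line makes a negligible contribution, by Lemma
\ref{lem:prod}(a). Let $g$ be a component of $(\su,\vt)$ and let $\phi\in H^1$,
with $\phi=0$ on $\Gamma$ if $g=W$. Then
\[
\langle\e\cT\Delta g,\phi\rangle=-\int\nabla X_g\cdot\nabla\phi
+\int\dz g\,\nabla W\cdot\nabla\phi-\int\phi\,\nabla W\cdot\nabla\dz g .
\]
For $\phi=X_g$ or $\theta X_g$, the last two terms are negligible by Lemma
\ref{lem:prod}(c),(d).

\emph{Heating.} We have
$\e\cT(\e|\nabla g|^2)=2\e\nabla g\cdot(\nabla X_g-\dz g\nabla W)$. Tested with
$pX_\vt$, this is $\lesssim\n{\e\nabla g}_{L^3}\cD\lesssim\e^{1/2}\cD$. When $\e\cT$
falls on the coefficients in $h$ or on $Q$, the result is $\lesssim\e\cD$.

\emph{Other terms.} By \eqref{small} and Lemma \ref{lem:prod}(b),
$\int|v\cdot\nh W||\dz U||X|\lesssim\e^{1/2}\cD^{7/8}$. The terms containing
$\nh W\,\e^{-1}\dz q$ or $X_v\cdot\nh W$ are negligible by Lemma \ref{lem:prod}(a).
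By \eqref{small}, we make a negligible error if we replace $\e D_t\vt$ by $X_\vt$,
$\e(D_t\su+f_0\su^\perp)$ by $X_\su$, $b$ by $\vt$, and the weights $p,\theta$ by
$1$. What remains is \eqref{X-identity}. The bound on $\mathcal N$ follows from
Lemma \ref{lem:prod}(a),(b).

The same estimates bound each right-hand side, and also $u\cdot\nabla X$, by
$C_M\cD\n\phi_{H^1}$ when tested with $\phi$. This gives \eqref{X-weak}.
\end{proof}

\subsection{Second-order estimate}

From now on in this section we also assume $\cI(0)\le M$ and $T\le1$. The letter
$\cK$ denotes any bound of the form
\[
\cK=C(1+\cI(0))+C_M(T^{1/8}+\e^{1/6}).
\]
Propositions \ref{prop:H1} and \ref{prop:X} give
\begin{equation}\label{level1}
\sup_{[0,T]}\bigl(\n U_{H^1}^2+\n X^2\bigr)
+\int_0^T\bigl(\n{\su,\vt}_{H^2}^2+\n{\Xi,F_\su,F_\vt}_{H^1}^2\bigr)dt\le\cK .
\end{equation}
We treat $F_\su$ and $F_\vt$ as sources in \eqref{stokes}. Tangential and normal
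derivatives are estimated separately, as in \cite{MN}.

\begin{proposition}\label{prop:H2}
We have $\sup_{[0,T]}\cE_1+\int_0^T\cD_1\,dt\le\cK$.
\end{proposition}

\begin{proof}
\emph{Step 1: the continuity equation.} We claim that for $|\alpha|=2$,
\begin{equation}\label{transport}
-2\e\int\rho\,\partial^\alpha r\,\partial^\alpha d
=\frac d{dt}\int\rho|\e\partial^\alpha r|^2+\cR .
\end{equation}
Apply $\partial^\alpha$ to \eqref{sys-r} and test with
$2\e^2\rho\,\partial^\alpha r$. The source and the commutator contribute at most
\[
C\n{\e\nabla^2r}\,\bigl\lVert\,|\nabla^2W|(1+|\dz r|)+|\nabla W||\nabla\dz r|
+\e|\nabla v||\nabla^2r|+\e|\nabla^2v||\nabla r|\,\bigr\rVert .
\]
This is $\cR$ by Lemma \ref{lem:prod}(d), \eqref{small}, and the bounds
$\n{\e\nabla v}_{L^\infty}\lesssim\e^{1/2}\cD^{1/2}$ and
$\n{\e\nabla^2v}_{L^6}\n{\nabla r}_{L^3}\n{\e\nabla^2r}
\lesssim\cD^{3/4}$.

\emph{Step 2: tangential derivatives.} Let $\partial$ be a horizontal derivative.
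Apply it to the last two equations of \eqref{stokes}, square, and integrate against
$\rho$. We get
\[
\int\rho\Bigl(|\nep\partial q|^2+|\e\Delta\partial\su|^2+\kappa^{-1}|\partial d|^2
+\kappa|\e\Delta\partial\vt|^2\Bigr)+I\le C\n{F_\su,F_\vt}_{H^1}^2,
\]
where $I=-2\e\int\rho(\nabla\partial q\cdot\Delta\partial u+\partial d\,\Delta\partial\vt)$.
Write $\Delta u_j=\partial_jd+\partial_iA_{ij}$ with
$A_{ij}=\partial_iu_j-\partial_ju_i$. The matrix $A$ is antisymmetric and
$A_{3j}=0$ on $\Gamma$. Hence
\[
I=-2\e\int\rho\nabla\partial r\cdot\nabla\partial d
+2\e\int\partial_i\rho\,\partial_j\partial q\,\partial A_{ij}
+2\e\int\partial d\,\nabla\rho\cdot\nabla\partial\vt .
\]
Since $\n{\nabla\rho}_{L^3}\lesssim\e^{1/2}$, the last integral is negligible, and so
is the part of the middle one that involves $v$. The part that involves $w$ is at
most
\[
C\n{\e\nabla^2q}\,\n{(1+|\dz r|)\nabla^2W}
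+C\n{\nabla\rho}_{L^3}\n{\nabla\dz q}\n{\nabla^2W}_{L^6}=\cR .
\]
We use \eqref{transport}, \eqref{level1} and elliptic regularity. The horizontal
momentum equation also gives $\e\dz\Delta v=\nh\dz q-\dz F_v$. Altogether,
\begin{equation}\label{tangential}
\sup_{[0,T]}\n{\e\nabla\nh r}^2+\int_0^T
\n{\nh\nep q,\ \nh d,\ \e\nabla^2\nh(\su,\vt),\ \e\nabla^3v}^2dt\le\cK .
\end{equation}

\emph{Step 3: the boundary.} Put $\beta=\e^{-1}\dz q-b$. On $\Gamma$ we have
$\Delta w=\dz d$, so \eqref{sys-u} gives $p\beta=\e^2\dz d$ there. Also
$\dz r=\e(\beta+b)$ on $\Gamma$. The normal derivative of \eqref{sys-r} therefore
becomes
\[
(\dt+v\cdot\nh)\beta+\e^{-4}p\beta=\e^{-1}\dz w-D_tb-(\beta+b)\dz w
\qquad\text{on }\Gamma .
\]
Here $\e D_tb=\theta^{-1}(X_\vt+\e v\cdot\nh\vt)$ is regular. Moreover,
\[
\n{\nabla v,\dz w}_{L^\infty}\lesssim\e^{-1}\cD^{1/2},\qquad
\n\beta_{L^2(\Gamma)}^2\le C\n\beta\n\beta_{H^1}\lesssim\e^{-2}.
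\]
Testing with $\beta$ yields
\[
\tfrac d{dt}\n\beta_{L^2(\Gamma)}^2+\e^{-4}\n\beta_{L^2(\Gamma)}^2
\lesssim\e^{-2}\cD^{1/2}\n\beta_{L^2(\Gamma)} .
\]
The bound on $\cI(0)$ gives $\n{\beta(0)}_{L^2(\Gamma)}^2\lesssim\e^{-1/2}$. Hence
\begin{equation}\label{boundary}
\int_0^T\n{\dz d}_{L^2(\Gamma)}^2dt\lesssim\e^{-1/2}.
\end{equation}

\emph{Step 4: normal derivatives.} By \eqref{stokes},
\begin{align*}
\e^{-1}\dz^2q-\e^2\dz^2d&=\dz F_W+\e\dz\Delta_hW-\e^2\dz^2\dvh v,\\
\dz d-\e\kappa\dz^3\vt&=\dz F_\vt+\e\kappa\dz\Delta_h\vt .
\end{align*}
The right-hand sides are controlled by \eqref{level1} and \eqref{tangential}. Square
as in Step 2. The cross terms are
\[
-2\e\int\rho\,\dz^2r\,\dz^2d+2\e\int\dz\rho\,\dz d\,\dz^2\vt
-2\e\Bigl[\int_{\mathbb T^2}\rho\,\dz d\,\dz^2\vt\,dx_h\Bigr]_{z=0}^{z=1}.
\]
The first is given by \eqref{transport}, and the second is negligible. The trace
inequality gives $\n{\dz^2\vt}_{L^2(\Gamma)}\lesssim\e^{-1/2}\cD^{1/2}$. So by
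\eqref{boundary}, the time integral of the third is $\lesssim\e^{1/4}$. Thus
\[
\sup_{[0,T]}\n{\e\dz^2r}^2
+\int_0^T\n{\e^{-1}\dz^2q,\ \e^2\dz^2d,\ \dz d,\ \e\dz^3\vt}^2dt\le\cK .
\]
Since $\dz w=d-\dvh v$, $r=q-\vt$ and $X_r=-d+R_1$, we now have
$\int_0^T\cD_1\le\cK$.

\emph{Step 5: bounds at fixed time.} An extension across $\Gamma$ gives
\[
\sup_{[0,T]}\n g_{H^2}^2\le C\bigl(\n{g(0)}_{H^2}^2+\n g_{L^2H^3}\n{\dt g}_{L^2H^1}\bigr),
\]
with $C$ independent of $T$. Apply this to $g=\e(\su,\vt)$ and use Lemma
\ref{lem:prod}(c). We obtain $\sup\e^2\n{\su,\vt}_{H^2}^2\le\cK$. Finally,
\eqref{stokes} and \eqref{level1} bound $\n{d,\e^{-1}\dz q}^2$ by $\cK$.
\end{proof}

\subsection{Anisotropic estimate and proof of Theorem \ref{thm:local}}

\begin{proposition}\label{prop:aniso}
For $t\le T$,
\[
\cE_2(t)+\int_0^t\cD_2\,ds\le\cK+C\int_0^t\cE_1^{3/5}\cD_1\cE_2\,ds .
\]
\end{proposition}

\begin{proof}
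By \eqref{sys-u} and \eqref{entropy},
\[
\dt v-\Delta v=-\e^{-1}\nh q-w\dz v+G_v,\qquad
c_p\dt\vt-\kappa\Delta\vt=\dt q-c_pw\dz\vt+G_\vt,
\]
where
\begin{align*}
G_v&=-v\cdot\nh v-f_0v^\perp-\e^{-1}(\theta-1)\nh q+(\rho^{-1}-1)\Delta v,\\
G_\vt&=-v\cdot\nh\sigma+W\e^{-1}\dz q-w+\kappa(\rho^{-1}-1)\Delta\vt+h .
\end{align*}
Test with $-\Lambda^{1/2}\dz^2v$ and $-\Lambda^{1/2}\dz^2\vt$. Since
$\dz(v,\vt)=0$ on $\Gamma$, the left-hand sides give the time derivative of a
quantity equivalent to $\cE_2$, plus at least $c\cD_2$.

The terms $(\rho^{-1}-1)\Delta(v,\vt)$ and $h-p^{-1}Q$ are
$\lesssim\e^{1/2}\cD^{1/2}$ in $L^2$ and $\lesssim\e^{-1/2}\cD^{1/2}$ in $H^1$. So they
are $\lesssim\e^{1/4}\cD^{1/2}$ in $H^{1/4}$. Every other term of $G_v$ and $G_\vt$ is
the product of a function bounded in $H^1$ and a regular function. The product law
$H^1\cdot H^{3/4}\subset H^{1/4}$ bounds it by $C_M\cD^{3/8}$ in $H^{1/4}$. Hence
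$G_v$ and $G_\vt$ contribute $\cR$.

The pressure contributes
$-\int\nh(\e^{-1}\dz q)\cdot\Lambda^{1/2}\dz v\lesssim\cD^{3/4}$. The term $\dt q$
contributes
\[
\frac d{dt}\int\dz q\,\Lambda^{1/2}\dz\vt-\int\Lambda^{1/2}(\e^{-1}\dz q)\,\dz(\e\dt\vt).
\]
The first integral is $\lesssim\e^{1/2}$ in absolute value. The second is
$\lesssim\cD^{3/4}$ by Lemma \ref{lem:prod}(c).

For $\zeta=\dz(v,\vt)$, the product law $H^{5/8}\cdot H^{5/8}\subset H^{1/4}$ on
$\mathbb T^2$ gives
\[
\n{\Lambda^{1/4}(w\zeta)}\le C\n{\Lambda^{5/8}\dz w}\n{\Lambda^{5/8}\zeta}
\le C\cE_1^{3/16}\cD_1^{5/16}\cE_2^{5/16}\cD_2^{3/16}.
\]
Multiply by $\cD_2^{1/2}$, use Young's inequality, and integrate in time.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
Suppose that $T$ and $\e$ are so small that $C_M(T^{1/8}+\e^{1/6})\le1$. Propositions
\ref{prop:H2} and \ref{prop:aniso} and Gr\"onwall's lemma then bound the left side of
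\eqref{apriori} by a number $M_1$ that depends only on $M_0$. Choose
$M=2(M_1+M_0)$, and then choose $T_0$ and $\e_0$. By continuity, \eqref{apriori}
persists on $[0,T_0]$ for as long as the solution exists. It bounds $\n U_{H^2}$, so
the solution exists on all of $[0,T_0]$.
\end{proof}

\section{Asymptotic limit}\label{sec:limit}

A sequence of solutions with $\e\to0$ is \emph{admissible on $[0,T]$} if it satisfies
\eqref{apriori} for some fixed $M$. In this section we consider such a sequence, with
$T$ arbitrary. We write $g\approx g'$ if $g-g'\to0$ in $L^2((0,T)\times\Omega)$.
Regular functions are bounded in $L^{10/3}((0,T)\times\Omega)$, so for them $\approx$
implies convergence in $L^3$.

\subsection{Wave decomposition and compactness}

System \eqref{NSF} conserves the three quantities
\[
\int\rho,\qquad \int\rho\bigl(c_v\theta+\e z+\tfrac12\e^2|\su|^2\bigr),\qquad
\Bigl|\int\rho v\Bigr| .
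\]
Expanding them in $\e$ gives the following fact. At any two times at which
$\cE\le M$, however far apart,
\begin{equation}\label{means}
m,\quad \int\vt\quad\text{and}\quad\Bigl|\int v\Bigr|\qquad
\text{change by at most }C_M\e .
\end{equation}
We decompose the unknowns as
\begin{equation}\label{decomp}
v=v_s+\nh\varphi,\qquad \vt=\vt_s+q'/c_p,\qquad w=w_s+\psi,
\end{equation}
where $w_s=-\int_0^z\dvh v_s$ and $\psi=\int_0^z\tilde d$. We have $W\approx0$, and
$\tilde q\to0$ in $L^2H^1$. By \eqref{stokes},
\begin{equation}\label{relations}
X_r\approx c_vX_\vt\approx\gamma^{-1}X_q\approx-d,\qquad
X_v\approx-\nh\bar q,\qquad X_W\approx\vt-\e^{-1}\dz q .
\end{equation}
Also $X\approx\e\dt U$, so $X\rightharpoonup0$. Hence $\psi$, $\varphi$ and $q'$ tend
weakly to zero.

\begin{proposition}[Compactness]\label{prop:compact}
Along a subsequence, \eqref{conv} holds and the limit is a solution of \eqref{PE} in
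$\mathbb E_T$. If $(v_s,\vt_s)(0)$ converges in $L^2$, the whole sequence converges.
\end{proposition}

\begin{proof}
The horizontal momentum equation is
\begin{equation}\label{horizontal}
\dt v+\e^{-1}\nh\bar q=-\e^{-1}\nh\tilde q-u\cdot\nabla v-f_0v^\perp
-\e^{-1}(\theta-1)\nh q+\rho^{-1}\Delta v .
\end{equation}
Its right side is $\lesssim\cD^{1/2}$ in $L^2$, and $\mathbb P$ annihilates
$\nh\bar q$. Together with \eqref{entropy}, this shows that $(v_s,\sigma)$ is bounded
in $L^2H^2\cap H^1L^2$. Since $c_p\vt_s=\sigma+m$, the Aubin--Lions lemma and
\eqref{means} give \eqref{conv}. The boundary conditions pass to the weak limit in
$L^2H^2$.

In \eqref{entropy}, $\nabla\sigma$ converges strongly and $u$ weakly, and $h\approx Q$.
This gives the temperature equation of \eqref{PE}. Now apply $\mathbb P$ to
\eqref{horizontal} and insert \eqref{decomp}. Up to vanishing errors, the only products
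of two weakly convergent factors are $\nh\varphi\cdot\nh\nh\varphi$ and
$\bar q'\nh\bar q'/c_p$. Both are gradients independent of $z$, so $\mathbb P$
annihilates them. Finally $\dz(\e^{-1}\tilde q)\rightharpoonup\vt_p$ by
\eqref{relations}, which is the hydrostatic balance. The last claim follows from
uniqueness in Proposition \ref{prop:PE}.
\end{proof}

In the rest of this section we assume that \eqref{conv} holds.

\begin{lemma}[The horizontal wave]\label{lem:horizontal}
With $C$ independent of $T$ and $M$,
\[
\int_0^T\n{\bar d,\nh\bar q}^2dt\le C\n{\nh\varphi(0),q'(0)}^2+o(1).
\]
\end{lemma}

\begin{proof}
The balance laws for mass, energy and entropy give the exact identity
\[
\frac{d\mathcal H}{dt}+\int\bigl(\theta^{-1}|\nabla\su|^2+\kappa|\nabla\vt|^2\bigr)=\int Qb,
\]
where
\[
\mathcal H=\int\Bigl[\tfrac12\rho|\su|^2+\e^{-2}c_v\rho(e^{\e\vt}-1-\e\vt)
+\e^{-2}e^{-\e z}(\e re^{\e r}-e^{\e r}+1)\Bigr].
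\]
By \eqref{small} and \eqref{decomp}, uniformly in $t$,
\[
2\mathcal H=\n{v_s}^2+c_p\n{\vt_s}^2+\n{\nh\varphi}^2+\gamma^{-1}\n{q'}^2
+m^2-2m\int\vt+o(1).
\]
By \eqref{means}, $m^2-2m\int\vt$ is constant up to $o(1)$. Insert \eqref{decomp} in
the dissipation. The cross terms vanish in the limit, by \eqref{conv}. Integrate in
time and subtract \eqref{PE-energy}.
\end{proof}

\subsection{Averaging of the acoustic waves}

We use the averaging method of \cite{Sch,Mas} in the following elementary form. Let
$\nu$ be $\e$ or $\e^2$. A sequence $a(t)$, bounded in $L^\infty(0,T)$, has
\emph{$\nu$-frequency $\omega$} if $\nu\dot a-i\omega a\to0$ in $L^1(0,T)$. Frequencies
add under multiplication. A sequence with nonzero frequency tends to zero weakly-$*$.

The vertical average of \eqref{horizontal}, and \eqref{relations}, give
\begin{equation}\label{hwave}
\e\dt\varphi\approx-\bar q',\qquad \e\dt\bar q'\approx-\gamma\Delta_h\varphi .
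\end{equation}
So the Fourier coefficient of $\bar q'$ at $l$ is a sum of two terms with
$\e$-frequencies $\pm\sqrt\gamma|l|$.

For the vertical wave, let $k=n\pi$ and $\omega_n=\sqrt\gamma\,k$, and put
\[
\xi_n=2\int_0^1X_q\cos kz\,dz,\qquad \chi_n=2\int_0^1X_W\sin kz\,dz,\qquad
a_n=\xi_n+i\sqrt\gamma\,\chi_n .
\]
We project \eqref{X-weak} on $\sin kz$ and $\cos kz$. We use
$\theta=1+\e\vt+O(\e^2\vt^2)$. We also use
$\n{\int_0^1X_v\cos kz\,dz}\lesssim\e\cD^{1/2}$, which follows from
\eqref{horizontal}. The result is
\begin{equation}\label{mode}
\begin{gathered}
\n{\e\dt a_n-i\e^{-1}\omega_na_n-S_n}_{H^{-1}(\mathbb T^2)}\le C_{M,n}\,\e\cD,\\
S_n=2\int_0^1\Bigl[X_W\cos kz+i\sqrt\gamma\,X_\vt\sin kz
+i\sqrt\gamma\,X_q\,\dz(\vt\sin kz)\Bigr]dz .
\end{gathered}
\end{equation}
In particular, the Fourier coefficients of $a_n$ have $\e^2$-frequency $\omega_n$. Those
of the complex conjugate $a_n^*$ have $\e^2$-frequency $-\omega_n$. Those of $\bar X_q$
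and $\bar q'$ have $\e^2$-frequency $0$.

\begin{proposition}[The slow flow does not feed the waves]\label{prop:average}
There are $c,C>0$, depending only on $c_v$ and $\kappa$, such that
\begin{equation}\label{averaged}
\cE_X(t)+c\int_s^t\n\Xi_{H^1}^2\le\cE_X(s)+C\int_s^t\n\Xi_{L^3}^3+o(1),
\end{equation}
uniformly in $0\le s\le t\le T$.
\end{proposition}

\begin{proof}
By \eqref{relations}, the means of $X_v$ and $X_\vt$ tend to zero in $L^2(0,T)$. Also
$X_W=0$ on $\Gamma$. So Poincar\'e's inequality converts the dissipation in
\eqref{X-identity} into that in \eqref{averaged}. It remains to study $\mathcal N$.

\emph{Reduction to finitely many modes.} Every term of $\mathcal N$ is a product of
three regular functions, except $\nh w\cdot\dz v\,X_q$. For this one, the product law
on $\mathbb T^2$ with exponents $-\frac1{16},\frac3{16},\frac78$ gives
\[
\Bigl|\int\nh w\cdot\zeta\,g\Bigr|
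\le C\n{\Lambda^{15/16}\dz w}\n{\Lambda^{3/16}\zeta}\n{\Lambda^{7/8}g}
\lesssim\n{\dz w}^{1/16}\n\zeta^{1/4}\n g^{1/8}\cD^{29/32},
\]
whenever $w=0$ on $\Gamma$, $\dz w$ and $g$ are regular, and
$\n{\Lambda^{1/4}\zeta}\lesssim1$. By this estimate and Lemma \ref{lem:prod}(a), each
term of $\mathcal N$ changes little in $L^1(0,T)$ when one of its factors changes
little in $L^2L^2$ and keeps these bounds. We may therefore use \eqref{decomp} and
\eqref{relations}, and replace the slow variables by their limits. We may also truncate
the acoustic variables to finitely many Fourier modes in $(x_h,z)$, with an error that
is small uniformly in $\e$.

Now sort the terms by their degree in the acoustic variables. The linear terms tend
weakly to zero. The cubic terms involve only $X$, $\dz\psi=\tilde d$, $\nh^2\varphi$,
$\bar q'$ and $\nh\bar q$. They are bounded by $C\n\Xi_{L^3}^3$, up to $o(1)$ in
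$L^1(0,T)$. Using $X_q\approx\bar X_q-\gamma\dz\psi$, the quadratic terms are
\begin{align*}
\mathcal N_1&=\int\Bigl[\bar X_q(\nh\psi\cdot\dz v_p+2\dz w_p\dz\psi)
+X_W\bigl(\gamma^{-1}\vt_p\bar X_q+c_p^{-1}\bar q'\dz w_p\bigr)\Bigr],\\
\mathcal N_2&=-\int(\nh\bar q\cdot\nh\bar v_p)\cdot\nh\bar q,\\
\mathcal N_3&=-\int\Bigl[\gamma\,\dz\psi\,(\nh\psi\cdot\dz v_p+2\dz w_p\dz\psi)
+\dz w_pX_W^2\Bigr].
\end{align*}
We show that each tends weakly to zero in $L^1(0,T)$. Write
$\psi=\sum\psi_n\sin n\pi z$, so that $\psi_n\approx-\xi_n/(\gamma n\pi)$.

In $\mathcal N_1$, each term pairs a vertical mode with a factor of $\e^2$-frequency
$0$. So $\mathcal N_1\rightharpoonup0$.

In $\mathcal N_2$, only pairs of wave vectors of equal length survive. If $g$ is an
eigenfunction of $\Delta_h$, then $\dvh\bar v_p=0$ gives
\[
\int(\nh g\cdot\nh\bar v_p)\cdot\nh g=-\int(\bar v_p\cdot\nh g)\Delta_hg=0 .
\]
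So $\mathcal N_2\rightharpoonup0$.

In $\mathcal N_3$, products of distinct vertical modes tend weakly to zero. So does
$\xi_n^2-\gamma\chi_n^2=\operatorname{Re}a_n^2$. Thus $\chi_n^2$ may be replaced by
$\gamma k^2\psi_n^2$, and mode $n$ contributes $-\gamma$ times
\[
\int\Bigl[\tfrac k4\sin2kz\;\dz v_p\cdot\nh\psi_n^2
+k^2\bigl(2\cos^2kz+\sin^2kz\bigr)\dz w_p\,\psi_n^2\Bigr].
\]
Integrate the first term by parts in $x_h$ and then in $z$. Since $\dvh v_p=-\dz w_p$,
it becomes $-\frac12k^2\int\cos2kz\,\dz w_p\,\psi_n^2$. The sum is therefore
$\frac32k^2\int\dz w_p\,\psi_n^2$. This vanishes, because $\psi_n$ does not depend on
$z$ and $w_p=0$ on $\Gamma$.

All these terms are equi-integrable in time. Hence their integrals over $(s,t)$ tend to
zero uniformly in $s$ and $t$.
\end{proof}

\subsection{Refraction of the vertical wave and proof of Theorem \ref{thm:limit}}

The next argument is in the spirit of the spectral approach to enhanced dissipation in
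\cite{CKRZ}. Diffusion makes the wave compact in space. A spatially compact wave can
survive a large potential only on its eigenfunctions, and here there are none.

\begin{proposition}\label{prop:refraction}
If $\vt_p(0)$ satisfies \eqref{G}, then $X_W\approx0$ and $\tilde X\approx0$.
\end{proposition}

\begin{proof}
Since $X$ is bounded in $L^2H^1$ and \eqref{relations} holds, it suffices to show that
$a_n\approx0$ for each $n$. Put $\Theta=(\vt_p)_{[n]}$. To remove the effect of the
horizontal wave, set
\[
y=a_ne^{i\lambda\varphi},\qquad \lambda=\frac{\omega_n}{2c_p}.
\]
The sequence $\varphi$ is bounded in $L^\infty H^2(\mathbb T^2)$. Hence $y$ is bounded in
$L^\infty L^2\cap L^2H^1$. For a trigonometric polynomial $\phi(x_h)$, we may test
\eqref{mode} with $e^{i\lambda\varphi}\phi$. Write $y_\phi=\int_{\mathbb T^2}y\phi$.

In $S_n$, replace $X_\vt$ by $X_q/c_p$ and expand $X_q$ and $X_W$ in vertical modes.
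Since $\int_0^1\sin kz\cos kz\,dz=0$, mode $n$ contributes
\[
2i\sqrt\gamma\,\xi_n\int_0^1\cos kz\,\dz(\vt\sin kz)\,dz
=\frac{i\omega_n}2\vt_{[n]}(a_n+a_n^*).
\]
We have $\vt_{[n]}\approx\Theta+\bar q'/c_p$. By \eqref{hwave}, the term
$\frac{i\omega_n}{2c_p}\bar q'a_n$ is cancelled when $\e\dt$ falls on
$e^{i\lambda\varphi}$. Therefore
\begin{equation}\label{y}
\e\dot y_\phi=\frac{i\omega_n}{\e}y_\phi+\frac{i\omega_n}2(\Theta y)_\phi+Z_\phi+o(1)
\qquad\text{in }L^1(0,T).
\end{equation}
Here $Z_\phi$ collects the terms that contain $\bar X_q$, some $a_j^*$, or some $a_j$
with $j\ne n$.

Truncate $X$ to finitely many Fourier modes. This changes $Z_\phi$ by an amount that is
small in $L^1(0,T)$, uniformly in $\e$. Each remaining term is a Fourier coefficient of
$\bar X_q$, $a_j^*$ or $a_j$, multiplied by the integral of $e^{i\lambda\varphi}$,
$\vt e^{i\lambda\varphi}$ or $\dz\vt\,e^{i\lambda\varphi}$ against a fixed smooth
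function. These integrals have $\e^2$-frequency $0$, by \eqref{hwave} and Lemma
\ref{lem:prod}(c). So no term of $Z_\phi$ has $\e^2$-frequency $\omega_n$. On the other
hand, $y_{\phi'}$ has $\e^2$-frequency $\omega_n$ for every $\phi'$. Hence
$Z_\phi y_{\phi'}^*\rightharpoonup0$.

Let $\mathsf K(t,x_h,x_h')$ be a weak-$*$ limit of $y(t,x_h)y^*(t,x_h')$ in
$L^\infty(0,T;L^2(\mathbb T^4))$. Use \eqref{y} to compute
$\e\frac d{dt}(y_\phi y_{\phi'}^*)$, which tends to zero in the sense of distributions.
The terms of order $\e^{-1}$ cancel, and in the limit we find
\[
\bigl(\Theta(t,x_h)-\Theta(t,x_h')\bigr)\mathsf K(t,x_h,x_h')=0 .
\]
By Proposition \ref{prop:PE}(ii) and Fubini's theorem, the first factor is nonzero almost
everywhere. So $\mathsf K=0$, and $\int_0^T|y_\phi|^2dt\to0$ for every $\phi$. Since $y$
is bounded in $L^2H^1$, it follows that $y\approx0$. Finally $|a_n|=|y|$.
\end{proof}

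\begin{proof}[Proof of Theorem \ref{thm:limit}]
By Theorem \ref{thm:local}, every sequence $\e\to0$ is admissible on $[0,T_0]$.
Estimate \eqref{small} and Proposition \ref{prop:compact} give the first assertions.
Under \eqref{G}, Proposition \ref{prop:refraction} and \eqref{relations} give
$\dz\psi\approx0$ and $\e^{-1}\dz q\approx\vt$. This proves \eqref{conv-w}. The same
proof applies on any interval on which the sequence is admissible.
\end{proof}

\section{Global existence and large-time behavior}\label{sec:global}

\subsection{Continuation to arbitrary finite times}

\begin{lemma}\label{lem:waves}
There are $\delta,c_1>0$, depending only on $c_v$ and $\kappa$, with the following
property. Let a sequence be admissible on $[0,T]$ and satisfy \eqref{conv} and
$\cE(0)\le M_0$.
\begin{enumerate}
\item[(i)] If $\cE_X(0)\le\delta$, then $\cE_X(t)\le2e^{-c_1t}\cE_X(0)+o(1)$ uniformly
on $[0,T]$.
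\item[(ii)] If $\cE_X(0)\le\delta$ or if \eqref{G} holds, then
$\sup_{[0,T]}\cE_X+\int_0^T\cE_X\le C(M_0)+o(1)$. The constant does not depend on $T$
or $M$.
\item[(iii)] Up to an error that tends to zero in $L^1(0,T)$,
\[
\cI\le C_*\bigl(\cE_X+\n{v_p,\vt_p}_{H^2}^2+m^2\bigr),
\]
where $C_*$ does not depend on $T$, $M$ or $M_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\n\Xi^2\le C\cE_X$. By \eqref{relations}, $\cE_X\le C\n\Xi^2+o(1)$ in
$L^1(0,T)$.

(i) Since $\n\Xi_{L^3}^3\le C\n\Xi\n\Xi_{H^1}^2$, the cubic term in \eqref{averaged} can
be absorbed as long as $\cE_X\le2\delta$, if $\delta$ is small. By continuity in time,
\[
\cE_X(t)+c\int_s^t\cE_X\le\cE_X(s)+o(1)\qquad\text{for all }0\le s\le t\le T .
\]
So, up to $o(1)$, $\cE_X$ is nonincreasing and is halved over each interval of length
$1/c$.

(ii) The first case follows from (i). Under \eqref{G}, Proposition
\ref{prop:refraction} gives $\Xi\approx\bar\Xi$ and $X_W\approx0$. Lemma
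\ref{lem:horizontal} then gives $\int_0^T\n\Xi^2\le CM_0+o(1)$. On $\mathbb T^2$ we have
$\n{\bar\Xi}_{L^3}^3\le C\n\Xi^2\n\Xi_{H^1}$. Hence \eqref{averaged} implies
\[
\cE_X(t)\le\cE_X(0)+C\int_0^t\n\Xi^2\cE_X+o(1),
\]
and Gr\"onwall's lemma applies.

(iii) The terms $\e^2\n U_{H^2}^2$, $\e^{-1}\n{\dz q}_{H^1}^2$ and $\n W_{H^1}^2$ are
$\lesssim\e\cD$. In the other terms insert \eqref{decomp}. The slow variables converge
in $L^2H^{3/2}$. By \eqref{relations}, $\n X$ controls $\n{\nh\varphi}_{H^1}$,
$\n{q'}_{H^1}$, $\n{\dz\psi}$ and $\n{\e^{-1}\dz q-\vt}$, up to $o(1)$ in $L^2(0,T)$.
The acoustic variables enter $\cE_2$ only through $\dz q$, which tends to zero in
$L^2H^1$.
\end{proof}

\begin{lemma}\label{lem:continuation}
Consider a sequence of data with $\e\to0$ and $\cI(0)\le M_0$, whose slow variables
converge in $L^2$. Assume either \eqref{G} or $\cE_X(0)\le\delta$. Then for every $T$,
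after finitely many terms are dropped, the sequence of solutions is admissible on
$[0,T]$.
\end{lemma}

\begin{proof}
By Theorem \ref{thm:local}, it is admissible on $[0,T_0(M_0)]$. Suppose that it is
admissible on $[0,T']$, with $T'\ge T_0(M_0)$. We apply Lemma \ref{lem:waves}(ii),(iii),
Proposition \ref{prop:PE}(i) and \eqref{means}. They give a number $M_1$, depending on
$M_0$ but not on $T'$, such that $\cI\le M_1$ on $[T_0(M_0)/2,T']$ outside a set of
measure $o(1)$. Put $\tau=\frac12\min\{T_0(M_0),T_0(M_1)\}$. For small $\e$ there is a
time in $[T'-\tau,T']$ at which $\cI\le M_1$. Theorem \ref{thm:local}, applied from that
time, shows that the sequence is admissible on $[0,T'+\tau]$. Since $\tau$ does not
depend on $T'$, the lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm:global}}

By \eqref{H} and \eqref{stokes}, we can choose $\delta_0$ so that \eqref{S} implies
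$\cE_X(0)\le\delta$ for small $\e$. Let $R$ be the radius in Proposition
\ref{prop:PE}(i), for the conserved quantities of $(v_{p,0},\vt_{p,0})$. Put
\[
M_*=C_*\bigl(\delta+R^2+\sup_\e m(0)^2\bigr)+1 .
\]
Call a time $t$ in the lifespan of a solution \emph{good} if $\cI(t)\le M_*$ and
$\cE_X(t)\le\delta$.

\emph{Step 1: a first good time.} By Lemma \ref{lem:continuation}, every sequence
$\e\to0$ is admissible on every bounded interval. This already gives the conclusions of
Theorem \ref{thm:limit} for all $T$. Take $T_1$ so large that
$\n{v_p,\vt_p}_{H^2}\le R$ for $t\ge T_1$, and that the constant in Lemma
\ref{lem:waves}(ii) is at most $\delta T_1/4$. For small $\e$, we then have
$\cE_X\le\delta$ on at least half of $[T_1,2T_1]$. By Lemma \ref{lem:waves}(iii), this
interval contains a good time.

\emph{Step 2: from one good time to the next.} Choose $T_*\ge1$ with
$2e^{-c_1T_*}\le\frac12$. We also require $T_*\ge t_1$ in Proposition \ref{prop:PE}(i),
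for all slow data compatible with $\cE\le M_*$. We claim that there are $\e_*,M'>0$ with
the following property. If $\e\le\e_*$ and $t_0$ is good, then the solution exists on
$[t_0,t_0+T_*+1]$, satisfies \eqref{apriori} there with constant $M'$, and has a good
time in $[t_0+T_*,t_0+T_*+1]$.

Otherwise there are $\e_j\to0$ and good times $t_j$ for which the claim fails with
$M'=j$. Translate $t_j$ to $0$, and pass to a subsequence whose slow data converge in
$L^2$. By \eqref{means}, the limit data have the same conserved quantities as
$(v_{p,0},\vt_{p,0})$, and $m$ keeps its initial value up to $o(1)$. By Lemma
\ref{lem:continuation}, the sequence is admissible on $[0,T_*+1]$. On $[T_*,T_*+1]$,
Lemma \ref{lem:waves}(i) gives $\cE_X\le\delta/2+o(1)$, and the limit solution is
bounded by $R$ in $H^2$. Lemma \ref{lem:waves}(iii) now provides a good time in this
interval for large $j$. This is a contradiction.

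Steps 1 and 2 give global existence and \eqref{global-bound} for all small $\e$.

\emph{Step 3: the attractor.} Let $\e_j\to0$ and $t_j\to\infty$. By
\eqref{global-bound}, the solutions translated by $t_j$ are admissible on every bounded
interval of $\mathbb R$, and they obey a common bound on $\cE$. By Proposition
\ref{prop:compact} and a diagonal argument, their slow variables converge along a
subsequence in $C_{\rm loc}(\mathbb R;L^2)$. The limit is a solution of \eqref{PE} that
is bounded in $H^1$ on $\mathbb R$. By \eqref{means}, it takes values in $\mathcal A$.

For any $T$ and large $j$, there is a good time in $[t_j-T-T_*-1,\,t_j-T]$. Lemma
\ref{lem:waves}(i) gives $\limsup_j\cE_X(t_j)\le2\delta e^{-c_1T}$. Hence $X(t_j)\to0$ in
$L^2$. By \eqref{stokes}, $d(t_j)\to0$ in $L^2$ and $\nabla q(t_j)\to0$ in $H^{-1}$. So
$\nh\varphi(t_j)$ and $q'(t_j)$ tend to zero in $L^2$, and $(v,\vt)(t_j)$ has the same
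limit as the slow variables. This proves \eqref{attr}. \qed

\section{Some remarks on the scope of the results}\label{sec:remarks}

\subsection{Loss of uniform higher regularity}

For isothermal flow, \cite{LL} bounds $(q,v,\e w)$ in $H^3$ and $(\dz w,\e^{-1}\dz q)$ in
$H^2$, uniformly in $\e$. By \eqref{sys}, such bounds, with $\vt$ added to the first
list, would bound $\Xi$ in $H^1$. For \eqref{NSF} this is false.

\begin{proposition}
Assume \eqref{H} and \eqref{G}. Suppose that $\n{\nh\varphi(0),q'(0)}\to0$ and
$\liminf\cE_X(0)>0$. Then $\sup_{[0,T]}\n\Xi_{H^1}\to\infty$ for every $T>0$.
\end{proposition}

\begin{proof}
Lemma \ref{lem:horizontal} and Proposition \ref{prop:refraction} give
$\int_0^T\cE_X\to0$. Suppose that $\Xi$ is bounded in $L^\infty(0,T;H^1)$ along a
sequence. Then \eqref{X-identity} gives $\cE_X(t)\ge\cE_X(0)-C_Mt^{1/8}-o(1)$ for small
$t$, which is a contradiction.
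\end{proof}

An example is $\vt_0=\cos2\pi x_1$, $q_0=\e zb(0)$, $v_0=0$ and
$0\ne w_0\in C_c^\infty(0,1)$. Here $\Xi(0)$ is bounded in $H^1$, and $X_W(0)$ vanishes
near $\Gamma$.

\subsection{Gravity and remaining questions}

The instability under constant gravity found in \cite[Section 6.2]{LL} concerns plane
waves that are periodic in $z$. Between walls, the singular pressure and gravity terms
together are skew-symmetric for the weight $p$, up to bounded terms. This is the
cancellation in Proposition \ref{prop:X}, and it is why gravity need not be small here.

When both \eqref{G} and \eqref{S} fail, we obtain only Theorems \ref{thm:local} and
\ref{thm:limit}. A large vertical wave may then persist, and we do not know whether it
stays regular. Our compactness arguments give no rate of convergence and no explicit
value of $\e_0$. Like \cite{LL}, we use the eddy viscosity $\Delta$. No-slip walls and
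degenerate viscosities are not covered.

\end{document}
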